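\documentclass[a4paper,11pt,reqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\setZ}{\mathbb{Z}}
\newcommand{\setB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\let\phi\varphi
\newcommand{\di}{\mathop{}\!\mathrm{d}}
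\newcommand{\dist}{\mathsf{d}}
\newcommand{\leb}{\mathscr{L}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[2]{\medskip\noindent\textbf{\underline{Step #1.}} [#2]\par\smallskip}
\newcommand{\topic}[1]{\bigskip\textbf{#1}\par\smallskip}

\title{A rectifiability result for metric measure spaces with asymptotically Gaussian heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the Minakshisundaram--Pleijel asymptotics. Suppose that the heat kernel of a strongly local Dirichlet space behaves like $a(x,y)(4\pi t)^{-\alpha/2}e^{-\dist^2(x,y)/4t}$ as $t\to0$, for some real $\alpha>0$ and some positive function $a$. Then $\alpha$ is an integer and the space is $\alpha$-rectifiable. The convergence is only pointwise, and no curvature bound, doubling property or Poincaré inequality is assumed. We also show that $a^2$ obeys a sharp bound of van Vleck type, and that the space is infinitesimally Euclidean if $a$ does not degenerate at the diagonal. If $a=1$ and the convergence is locally uniform, the space is $\setR^\alpha$.
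\end{abstract}

\tableofcontents

\section{Introduction}

On a complete Riemannian manifold of dimension $n$, heat spreads for a short time almost as it does in $\setR^n$. If $y$ is not in the cut locus of $x$, the heat kernel satisfies
\begin{equation}\label{eq:MP}
p(x,y,t)\sim \frac{a(x,y)}{(4\pi t)^{n/2}}\,e^{-\frac{\dist^2(x,y)}{4t}}\qquad\text{as } t\to0,
\end{equation}
see \cite{MP49,Mo75}. The amplitude $a$ is positive. Its square, the van Vleck determinant, is the Jacobian of $\exp_x^{-1}$ at $y$.

Formula \eqref{eq:MP} makes sense on any metric measure space carrying a Dirichlet form, with a real number $\alpha$ in place of $n$. Its usual weak forms say little about the regularity of the space. Varadhan's formula $4t\log p\to-\dist^2$ holds, in an integrated sense, for general local Dirichlet forms \cite{HR03}. Two-sided Gaussian bounds, with unspecified constants in the exponent, amount to the doubling and Poincaré properties \cite{St96}. These hold on the Heisenberg group, and on fractal spaces of any real dimension $\alpha>1$ \cite{La00}. At the other extreme, G.~Carron and D.~Tewodrose \cite{CT19} showed that a kernel which is exactly Gaussian, for all points and all times, occurs only on $\setR^n$. They also showed that a kernel uniformly close to the Gaussian one makes balls Gromov--Hausdorff close to Euclidean balls.

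This leaves the question of which spaces satisfy \eqref{eq:MP} itself, when the amplitude is unknown and nothing is assumed to be small or uniform. We show that they have integer dimension and are rectifiable.

We call \emph{Dirichlet space} a proper metric space $(X,\dist)$ with a Radon measure $\mu$ of full support and a strongly local regular symmetric Dirichlet form $\cE$ whose energy measure $\Gamma$ satisfies
\begin{equation}\label{eq:A}\tag{A}
\Lip_c(X)\subset\cD(\cE)\qquad\text{and}\qquad\Gamma(f)\le\Lip(f)^2\mu\quad\forall f\in\Lip_c(X).
\end{equation}
Condition \eqref{eq:A} holds whenever $\dist$ is the intrinsic distance of $\cE$, see \cite{KZ12}. If $\cE$ has a heat kernel $p$ and $\alpha>0$ is given, we set
$$
u_t(x,y):=(4\pi t)^{\alpha/2}e^{\frac{\dist^2(x,y)}{4t}}p(x,y,t),\qquad a(x,y):=\liminf_{t\to0}u_t(x,y).
$$
An $n$-dimensional \emph{chart} $(E,H)$ consists of a compact set $E\subset X$ and a Lipschitz map $H=(h_1,\dots,h_n):X\to\setR^n$ which is bi-Lipschitz on $E$ and satisfies $H_\#(\mu|_E)\ll\leb^n$. The space is \emph{$n$-rectifiable} if countably many such charts cover $\mu$-almost all of it. Here is our main result.

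\begin{theorem}\label{th:main}
Let $(X,\dist,\mu,\cE)$ be a Dirichlet space with a heat kernel, and let $\alpha>0$. Assume that for $\mu$-a.e.~$x\in X$:
\begin{enumerate}
\item[(i)] $\limsup_{t\to0}u_t(x,x)<+\infty$,
\item[(ii)] the set $\{y\in X: a(x,y)>0\}$ has positive measure.
\end{enumerate}
Then $\alpha$ is an integer $n$ and $(X,\dist,\mu)$ is $n$-rectifiable.
\end{theorem}

In particular, the conclusion holds if $u_t(x,y)$ has a finite positive limit for all $x,y$. Neither assumption can be dropped. The Heisenberg group satisfies (i) with $\alpha=4$ and, by \cite{BA88}, it satisfies (ii) with $\alpha=3$. A single base point is not enough either: for any $\alpha>0$, the half-line with measure $r^{\alpha-1}\di r$ satisfies (i) and (ii) at the origin. Finally, finite metric graphs satisfy both assumptions, so $X$ need not be a manifold.

Once charts are available, we can compare $a$ with its Riemannian value. For a chart $(E,H)$ and $y\in X$, the function $\frac12\dist^2(H^{-1}(\cdot),y)$ is Lipschitz on $H(E)$. Let $\xi(x,y)\in\setR^n$ be its gradient at $H(x)$, which is defined for a.e.~$x\in E$.

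\begin{theorem}\label{th:vanVleck}
Under the assumptions of Theorem \ref{th:main}, for any chart $(E,H)$ and any Borel set $W\subset\setR^n\times\setR^n$,
$$
\iint_{\{(x,y)\in E\times X\,:\,(H(x),\xi(x,y))\in W\}}a^2\di\mu\di\mu\le\leb^{2n}(W).
$$
\end{theorem}

On a Riemannian manifold, $\xi(x,y)$ is the covector dual to $-\exp_x^{-1}(y)$, and equality holds for every $W$ in the range of $(H,\xi)$. So the statement is sharp: roughness may damp the amplitude below the van Vleck value, but cannot raise it. We use this bound to identify the infinitesimal geometry of $X$.

\begin{theorem}\label{th:tangent}
Assume moreover that $\operatorname{ess\,liminf}_{y\to x}a(x,y)>0$ for $\mu$-a.e.~$x$. Then for any $\eps>0$, almost all of $X$ is covered by countably many charts $(E,H)$ on which $H$ is $(1+\eps)$-bi-Lipschitz and $|\Gamma(h_i,h_j)-\delta_{ij}|\le\eps$ a.e.
\end{theorem}

As a consequence, the exact constant $4$ in a Gaussian lower bound forces Euclidean tangents, however small the constant in front may be.

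\begin{corollary}\label{cor:bounds}
Let $(X,\dist,\mu,\cE)$ be a Dirichlet space with a heat kernel. Assume that for some $\alpha,c,C>0$,
$$
p(x,x,t)\le Ct^{-\alpha/2}\qquad\text{and}\qquad p(x,y,t)\ge c\,t^{-\alpha/2}e^{-\frac{\dist^2(x,y)}{4t}}
$$
whenever $t\le1$ and $\dist(x,y)\le1$. Then $\alpha$ is an integer $n$, the space is $n$-rectifiable, and its tangent cone is $\setR^n$ at $\mu$-a.e.~point.
\end{corollary}

By the Cheeger--Yau inequality \cite{CY81}, these bounds hold on compact non-collapsed Ricci limit spaces, whose rectifiability is due to J.~Cheeger and T.~H.~Colding \cite{CC00}. Rectifiability is also known for $\mathrm{RCD}(K,N)$ spaces \cite{MN19} and, by recent work of S.~Li \cite{Li26}, for non-collapsed spaces with the measure contraction property. All these results start from a curvature condition, whereas we have neither volume monotonicity nor a splitting theorem at our disposal.

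Our last result shows that, for Dirichlet spaces, the identity assumed in \cite{CT19} is needed only in the limit $t\to0$.

\begin{theorem}\label{th:rigidity}
Let $(X,\dist,\mu,\cE)$ be a Dirichlet space with a heat kernel such that $u_t\to1$ locally uniformly on $X\times X$ as $t\to0$. Then $\alpha$ is an integer and $(X,\dist,\mu)$ is the Euclidean space $\setR^\alpha$ with its Lebesgue measure.
\end{theorem}

Flat tori show that convergence almost everywhere would not suffice here.

Let us describe the proof of Theorem \ref{th:main}. Let $k(x)$ be the rank of $\Gamma$ on Lipschitz functions at $x$. This is a version of M.~Hino's pointwise index, or martingale dimension \cite{Hi10}. Recent works bound the martingale dimension from above by the Hausdorff or the spectral dimension \cite{EM25,CM26}. Our key point is that (ii) gives a bound in the opposite direction: $k\ge\alpha$.

To see this, we use the Phragmén--Lindelöf method of T.~Coulhon and A.~Sikora \cite{CS08} to move $u_t$ to nearly imaginary times. There, its integral becomes $\tau^{-\alpha/2}$ times the pairing of a contraction of $L^2$ with the oscillating kernel $e^{i\tau\dist^2(x,y)}$, where $\tau\to+\infty$. On suitable pieces of $X$, each function $e^{i\tau\dist^2(\cdot,y)}$ is one of about $\eps^{-k}$ plane waves multiplied by a function of frequency $\eps\tau$. By (i), functions of frequency $\eps\tau$ account for about $(\eps\tau)^\alpha$ dimensions. Hence the oscillating kernel has approximate rank $\eps^{\alpha-k}\tau^\alpha$, and the pairing is $o(\tau^{\alpha/2})$ when $k<\alpha$. This way of counting states is in the spirit of H.~Landau \cite{La67}. Done with exact constants, it also gives Theorem \ref{th:vanVleck}.

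The passage from $k\ge\alpha$ to rectifiability rests on known ideas. Following S.~Eriksson-Bique and M.~Murugan \cite{EM25}, we get $\alpha=n$ from the theorem of G.~De Philippis and F.~Rindler \cite{DR16}. That $n$ independent directions make an $n$-dimensional space rectifiable was shown by D.~Bate and S.~Li \cite{BL17} and by D.~Bate and J.~Weigt \cite{BW25}, in the language of Alberti representations. We include a direct proof for our setting, based on the compactness argument of \cite{Al86,DR16}.

Section 2 gathers preliminary material. We prove $k\ge\alpha$ in Section 3 and complete the proof of Theorem \ref{th:main} in Section 4. Theorem \ref{th:vanVleck} is proved in Section 5, Theorem \ref{th:tangent} and Corollary \ref{cor:bounds} in Section 6, and Theorem \ref{th:rigidity} in Section 7.

\section{Preliminaries}

We fix a Dirichlet space $(X,\dist,\mu,\cE)$ with a heat kernel, and a number $\alpha>0$. Open balls are written $B_r(x)$ in $X$ and $\setB_r(z)$ in $\setR^n$, with $\setB_r:=\setB_r(0)$. We write $\haus^\alpha$ for the Hausdorff measure and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. Integrals on $X$ and $X\times X$ are taken with respect to $\mu$ and $\mu\otimes\mu$ unless stated otherwise.

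\topic{Dirichlet forms.}

We refer to \cite{FOT11} for the following facts. We have $\cE(f,g)=\int\di\Gamma(f,g)$. The map $\Gamma$ extends to $\cD_{loc}(\cE)$, obeys the Leibniz and chain rules, and $\Gamma(f)$ vanishes on $\{f=0\}$ for continuous $f$. The generator $L\le0$ is defined by $\cE(f,g)=-\int gLf$, and $P_z:=e^{zL}$ is a contraction of $L^2$ for $\re z>0$. The energy of a complex function is the sum of the energies of its real and imaginary parts.

By \eqref{eq:A}, locally Lipschitz functions belong to $\cD_{loc}(\cE)$, and multiplication by a bounded Lipschitz function preserves $\cD(\cE)$. If $f$ is Lipschitz and $g\in\cD(\cE)$, the Cauchy--Schwarz inequality shows that $\Gamma(f,g)\ll\mu$. We use the same symbol for its density. It satisfies
\begin{equation}\label{eq:CS}
|\Gamma(f,g)|\le\Lip(f)\,\gamma_g,
\end{equation}
where $\gamma_g^2\in L^1$ is the density of the absolutely continuous part of $\Gamma(g)$.

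\topic{Heat kernel in complex time.}

A heat kernel is a Borel function $p:X\times X\times(0,+\infty)\to[0,+\infty)$, symmetric in $(x,y)$, which represents $P_t$ and satisfies the Chapman--Kolmogorov identity everywhere. Then $\|p(x,\cdot,s)\|_2^2=p(x,x,2s)$, and this quantity is non-increasing in $s$. The formula
$$p(x,y,z):=\int P_{z-2s}[p(x,\cdot,s)]\;p(y,\cdot,s),\qquad 0<2s<\re z,$$
extends $p$ holomorphically to $\{\re z>0\}$. This extension is the kernel of $P_z$, and
\begin{equation}\label{eq:L2}
\|p(x,\cdot,z)\|_2^2=p(x,x,2\re z).
\end{equation}
In particular $p$ is continuous in $t$, so $a$ is a Borel function.

\topic{Davies--Gaffney estimates.}

The next lemma is the classical computation of \cite{Da92}. We keep a term that is usually discarded.

\begin{lemma}\label{lem:Davies}
Let $\rho$ be bounded and $1$-Lipschitz, $\lambda>0$ and $f\in L^2$ real. Then $f_t:=e^{\lambda\rho-\lambda^2t}P_tf$ satisfies, for all $T>0$,
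$$
\|f_T\|_2^2+2\lambda^2\int_0^T\!\!\int(1-\Gamma(\rho))f_t^2\di\mu\di t\le\|e^{\lambda\rho}f\|_2^2.
$$
\end{lemma}

\begin{proof}
The Leibniz rule gives $\cE(g,e^{2\lambda\rho}g)=\cE(e^{\lambda\rho}g)-\lambda^2\int\Gamma(\rho)e^{2\lambda\rho}g^2$ for $g\in\cD(\cE)$. Hence
$\frac{\di}{\di t}\|f_t\|_2^2=-2\cE(f_t)-2\lambda^2\int(1-\Gamma(\rho))f_t^2$, and we integrate in $t$.
\end{proof}

For Borel sets $A,B$, the choice $\rho=\min(\dist(A,\cdot),\dist(A,B))$ and $\lambda=\dist(A,B)/2t$ gives
\begin{equation}\label{eq:DG}
\|1_BP_t1_A\|_{L^2\to L^2}\le e^{-\frac{\dist^2(A,B)}{4t}}.
\end{equation}
By \cite[Section 3]{CS08}, this is equivalent to finite propagation speed: if $f$ vanishes outside $B_r(x)$, then $\cos(s\sqrt{-L})f$ vanishes outside the closed ball of radius $r+|s|$ about $x$.

\topic{Admissible sets.}

\begin{definition}
A compact set $E\subset X$ is \emph{admissible}, with constant $M$, if $p(x,x,t)\le Mt^{-\alpha/2}$ for all $x\in E$ and $t\in(0,1]$.
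\end{definition}

Under assumption (i) of Theorem \ref{th:main}, every Borel set is, up to a null set, a countable disjoint union of admissible sets. Let $\Pi_\lambda$ be the spectral projector of $-L$ on $[0,\lambda^2]$.

\begin{lemma}\label{lem:admissible}
Let $E$ be admissible with constant $M$.
\begin{enumerate}
\item[(a)] For any Borel set $A\subset E$ and any $\lambda\ge1$, we have $\|1_A\Pi_\lambda\|_{\HS}^2\le eM\lambda^\alpha\mu(A)$.
\item[(b)] There is $c=c(\alpha,M)>0$ such that $\mu(B_r(x))\ge cr^\alpha$ for all $x\in\supp(\mu|_E)$ and $r\le1$. In particular $\haus^\alpha(\supp(\mu|_E))<+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $s=1/(2\lambda^2)$. Then $\|\Pi_\lambda f\|_2^2\le e\|P_sf\|_2^2$ for all $f$. Since $\|P_s1_A\|_{\HS}^2=\int_Ap(x,x,2s)$, we get (a). If $f\in L^2$ vanishes outside $E$, Minkowski's inequality also gives
\begin{equation}\label{eq:L1L2}
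\|\Pi_\lambda f\|_2^2\le eM\lambda^\alpha\|f\|_1^2.
\end{equation}

For (b), fix $\beta\in C_c^\infty((-1,1))$ with integral $1$, and set
$$
\Phi(s):=\int\beta(\tau)\cos(s\tau)\di\tau,\qquad
\Psi(s):=\frac{1-\Phi(s)}{s^2}=\int\beta(\tau)\int_0^{|\tau|}(|\tau|-\sigma)\cos(s\sigma)\di\sigma\di\tau.
$$
Take $f=1_{E\cap B_r(x)}$, which is non-zero. Put $g=\Phi(r\sqrt{-L})f$ and $v=r^2\Psi(r\sqrt{-L})f$. By finite propagation speed, $g$ and $v$ vanish outside $B_{2r}(x)$. Moreover $Lv=g-f$. Testing this against a function of $\Lip_c(X)$ equal to $1$ on $B_{3r}(x)$, we get $\int g=\int f$ by strong locality. As $\Phi$ decays rapidly, summing \eqref{eq:L1L2} over $\lambda=2^j/r$, $j\ge0$, gives $\|g\|_2\le Cr^{-\alpha/2}\|f\|_1$. Therefore
$$\|f\|_1=\int g\le C\mu(B_{2r}(x))^{1/2}r^{-\alpha/2}\|f\|_1,$$
which is the lower bound. The last assertion follows from the $5r$-covering lemma.
\end{proof}

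\topic{Currents and metric differentials.}

We shall use the following two theorems. The first one is \cite[Cor.~1.12]{DR16}, written for vector-valued measures.

\begin{theorem}[De Philippis--Rindler]\label{th:DR}
Let $T_1,\dots,T_n$ be finite $\setR^n$-valued measures on $\setR^n$ whose divergences are finite measures. Let $\nu$ be a finite positive measure such that the Radon--Nikodym derivatives $\di T_i/\di\nu$ are linearly independent $\nu$-a.e. Then $\nu\ll\leb^n$.
\end{theorem}

\begin{theorem}[Kirchheim \cite{Ki94}]\label{th:Kirchheim}
Let $\Omega\subset\setR^n$ be compact and $f:\Omega\to X$ bi-Lipschitz. For a.e.~$z\in\Omega$ there is a norm $N_z$, depending measurably on $z$, such that $\dist(f(z),f(z'))=N_z(z-z')+o(|z-z'|)$ as $z'\to z$ in $\Omega$.
\end{theorem}

\section{A lower bound on the rank of the Dirichlet form}

In this section, we show that the amplitude vanishes wherever $\Gamma$ has rank less than $\alpha$.

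\subsection{From real to imaginary time}

Let $E$ be admissible and $K\subset X$ compact, and set $R:=\diam(E\cup K)$. Fix $\eta\in(0,1]$. For $\tau\ge1$ and $T\in L^2(E\times X)$, we set
$$
I_\tau(T):=\Big(\frac\pi\tau\Big)^{\alpha/2}\iint_{E\times X}T(x,y)\,p\Big(x,y,\frac1{4(\eta+i\tau)}\Big).
$$
If $B:L^2(X)\to L^2(E)$ is a bounded operator and $T\in L^2(X\times X)$, we write $BT$ for the function obtained by applying $B$ in the first variable.

\begin{lemma}\label{lem:two}
There is a constant $C$, independent of $\tau$, such that
\begin{align}
|I_\tau(T)|&\le C\|T\|_2,\label{eq:first}\\
|I_\tau(BT)|&\le(\pi/\tau)^{\alpha/2}\|B\|_{\HS}\|T\|_2.\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
If $\re w\ge\eta$ and $z=1/(4w)$, then $2\re z\ge\eta/(2|w|^2)$. So \eqref{eq:L2} gives
\begin{equation}\label{eq:HSbound}
\|p(\cdot,\cdot,1/(4w))\|_{L^2(E\times X)}\le C|w|^{\alpha/2},
\end{equation}
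and \eqref{eq:first} follows. For \eqref{eq:second}, we move $B$ onto the other factor by transposition. This produces the kernel of the operator $B^{\top}1_EP_z$. Its $L^2$-norm is at most $\|B\|_{\HS}$ because $P_z$ is a contraction.
\end{proof}

\begin{proposition}\label{prop:PL}
For any bounded real Borel function $\chi$ vanishing outside $E\times K$,
$$
\limsup_{t\to0}\Big|\iint\chi u_t\Big|\le\limsup_{\tau\to+\infty}\Big|I_\tau\big(\chi e^{(\eta+i\tau)\dist^2}\big)\Big|.
$$
\end{proposition}

\begin{proof}
The function
$$
F(w):=\Big(\frac\pi w\Big)^{\alpha/2}\iint\chi(x,y)\,e^{w\dist^2(x,y)}\,p\Big(x,y,\frac1{4w}\Big)
$$
is holomorphic on $\{\re w>0\}$, and $F(1/(4t))=\iint\chi u_t$. By \eqref{eq:HSbound}, we have $|F(w)|\le Ce^{R^2\re w}$ for $\re w\ge\eta$. In particular $F$ is bounded on the line $\{\re w=\eta\}$.

Given $\eps>0$, split $E$ and $K$ into finitely many Borel sets so small that $\dist^2\le\dist^2(A,A')+\eps$ on each product $A\times A'$ of two pieces. Then \eqref{eq:DG} gives $|F(w)|\le C_\eps e^{\eps w}$ for real $w\ge\eta$. So $e^{-\eps w}F(w)$ is of exponential type, and is bounded on the boundary of each of the two quadrants of $\{\re w\ge\eta\}$. By the Phragmén--Lindelöf theorem it is bounded in the half-plane, hence bounded by its supremum on $\{\re w=\eta\}$. Letting $\eps\to0$, we find that $F$ is bounded on $\{\re w\ge\eta\}$.

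Thus $F$ is the Poisson integral of its values on $\{\re w=\eta\}$. The harmonic measure of a bounded segment of this line tends to $0$ as $w\to+\infty$. Therefore
$$\limsup_{w\to+\infty}|F(w)|\le\limsup_{|\tau|\to+\infty}|F(\eta+i\tau)|.$$
Since $F(\bar w)=\overline{F(w)}$, we may restrict to $\tau>0$, and the result follows.
\end{proof}

\subsection{The rank}

As $\cD(\cE)$ is separable, we can fix a sequence $(f_j)_j\subset\Lip_c(X)$ which is dense in $\Lip_c(X)$ for the norm of $\cD(\cE)$. The \emph{rank} is defined almost everywhere by
$$
k(x):=\sup_m\ \rank\big(\Gamma(f_i,f_j)(x)\big)_{i,j\le m}\in\{0,1,\dots,+\infty\}.
$$
For a Lipschitz map $H=(h_1,\dots,h_l)$, we write $G:=(\Gamma(h_i,h_j))_{i,j}$. This is a bounded non-negative symmetric matrix.

Let $l\ge0$ be an integer. Under assumption (i), any Borel subset of $\{k\ge l\}$ is covered, up to a null set, by countably many admissible sets $E$ with the following property:
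\begin{equation}\label{eq:G}
G\ge\delta\,\mathrm{Id}\ \text{ on $E$, for some $\delta>0$ and some $H=(f_{j_1},\dots,f_{j_l})$.}
\end{equation}

Assume in addition that $k=l$ on $E$. For a locally Lipschitz function $f$, set $V_f:=G^{-1}\Gamma(H,f)$ on $E$. When $f=f_j$, the matrix of $\Gamma$ on $(h_1,\dots,h_l,f)$ has rank $l$, so $\Gamma(f)=V_f\cdot GV_f$ a.e.~on $E$. By density and locality this holds for every locally Lipschitz $f$. Applying it to $f-v\cdot H$, with $v\in\setR^l$ constant, we get
\begin{equation}\label{eq:span}
\Gamma(f-v\cdot H)=(V_f-v)\cdot G(V_f-v)\qquad\text{a.e.~on }E.
\end{equation}
For $l=0$, this means $\Gamma(f)=0$ a.e.~on $E$.

\subsection{Vanishing of the amplitude}

\begin{proposition}\label{prop:key}
Let $E$ be an admissible set satisfying \eqref{eq:G}, with $k=l<\alpha$ on $E$. Then $\iint_{E\times K}u_t\to0$ as $t\to0$, for any compact set $K\subset X$.
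\end{proposition}

\begin{proof}
Take $\eta=1$ and write $\sigma_y:=\dist^2(\cdot,y)$. By Proposition \ref{prop:PL}, it is enough to show that $I_\tau(T_\tau)\to0$, where $T_\tau(x,y):=1_{E\times K}(x,y)\,e^{(1+i\tau)\sigma_y(x)}$. Fix $\eps\in(0,1)$ and $N\ge1$. Below, $C$ does not depend on $\eps$, $N$ or $\tau$, and $C_\eps$ does not depend on $N$ or $\tau$.

\step{1}{Reduction to finitely many plane waves}

Let $\zeta\in\Lip_c(X)$ be equal to $1$ near $E$. The map $K\ni y\mapsto\zeta\sigma_y$ is continuous in $L^2$ and bounded in $\cD(\cE)$, hence weakly continuous in $\cD(\cE)$. So $V(x,y):=V_{\sigma_y}(x)$ defines an element of $L^2(E\times K;\setR^l)$, and $|V|\le C$.

We approximate $V$ by a step function on a product partition, and round its values to $\eps\setZ^l$. This gives a set $\Lambda\subset\eps\setZ^l\cap\setB_C$, finitely many disjoint compact sets $A_j\subset E$ and Borel maps $v_j:K\to\Lambda$ such that
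\begin{equation}\label{eq:step}
\#\Lambda\le C\eps^{-l},\qquad\mu\Big(E\setminus\bigcup_jA_j\Big)\le\eps^2,\qquad\sum_j\iint_{A_j\times K}|V(x,y)-v_j(y)|^2\le C\eps^2.
\end{equation}
Choose $\phi_j\in\Lip_c(X)$ with values in $[0,1]$, equal to $1$ on $A_j$, supported within distance $1$ of $E$, and such that $\sum_j\mu(\supp\phi_j\setminus A_j)\le\eps^2$. For $y\in K$, set
$$
g_{j,y}:=\phi_j\,e^{\sigma_y}\,e^{i\tau(\sigma_y-v_j(y)\cdot H)},
$$
so that $T_\tau(\cdot,y)=e^{i\tau v_j(y)\cdot H}g_{j,y}$ on $A_j$. The chain rule gives
$$
\cE(g_{j,y})=\cE(\phi_je^{\sigma_y})+\tau^2\int\phi_j^2e^{2\sigma_y}\,\Gamma(\sigma_y-v_j(y)\cdot H).
$$
The last integrand is bounded by $C$ everywhere. On $A_j$ it is bounded by $C|V-v_j|^2$, thanks to \eqref{eq:span}. Therefore
\begin{equation}\label{eq:energy}
\sum_j\int_K\|g_{j,y}\|_2^2\di\mu(y)\le C,\qquad\sum_j\int_K\cE(g_{j,y})\di\mu(y)\le C_\eps+C\eps^2\tau^2.
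\end{equation}
Set $\lambda:=N\eps\tau$, and take $\tau$ so large that $\lambda\ge1$. We write $T_\tau=T'+T''$, where
$$
T'(\cdot,y):=1_K(y)\sum_j1_{A_j}\,e^{i\tau v_j(y)\cdot H}\,\Pi_\lambda g_{j,y}.
$$

\step{2}{High frequencies}

The spectral theorem gives $\|g-\Pi_\lambda g\|_2^2\le\lambda^{-2}\cE(g)$. Since the sets $A_j$ are disjoint, \eqref{eq:step} and \eqref{eq:energy} imply
$$\|T''\|_2^2\le C\eps^2+\frac{C_\eps+C\eps^2\tau^2}{(N\eps\tau)^2}.$$
By \eqref{eq:first}, we get $\limsup_{\tau}|I_\tau(T'')|\le C(\eps+N^{-1})$.

\step{3}{Low frequencies}

For each $j$ and each $v\in\Lambda$, let $B_{j,v}:=1_{A_j}e^{i\tau v\cdot H}\Pi_\lambda$. Let $S_{j,v}(\cdot,y):=g_{j,y}$ if $y\in K$ and $v_j(y)=v$, and $S_{j,v}(\cdot,y):=0$ otherwise. Then $T'=\sum_{j,v}B_{j,v}S_{j,v}$. By Lemma \ref{lem:admissible}(a), \eqref{eq:step} and \eqref{eq:energy},
$$
\sum_{j,v}\|B_{j,v}\|_{\HS}^2\le C\eps^{-l}\lambda^\alpha,\qquad\sum_{j,v}\|S_{j,v}\|_2^2\le C.
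$$
So \eqref{eq:second} and the Cauchy--Schwarz inequality give $|I_\tau(T')|\le CN^{\alpha/2}\eps^{(\alpha-l)/2}$. Altogether,
$$
\limsup_{\tau\to+\infty}|I_\tau(T_\tau)|\le C\big(\eps+N^{-1}+N^{\alpha/2}\eps^{(\alpha-l)/2}\big).
$$
We conclude by letting $\eps\to0$ and then $N\to+\infty$.
\end{proof}

\begin{corollary}\label{cor:rank}
Under the assumptions of Theorem \ref{th:main}, we have $k\ge\alpha$ almost everywhere.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:key} and Fatou's lemma, $a=0$ a.e.~on $\{k<\alpha\}\times X$. By (ii), the set $\{k<\alpha\}$ is null.
\end{proof}

\section{Construction of the charts}

In this section, we prove Theorem \ref{th:main}. Let $n$ be the smallest integer with $n\ge\alpha$. By Corollary \ref{cor:rank}, almost all of $X$ is covered by countably many admissible sets $E$ of positive measure which satisfy \eqref{eq:G} with $l=n$. We fix one of them. Replacing $E$ by $\supp(\mu|_E)$ and using Lemma \ref{lem:admissible}(b), we may assume that
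\begin{equation}\label{eq:lower}
\haus^\alpha(E)<+\infty\qquad\text{and}\qquad\mu(B_r(x))\ge cr^\alpha\quad\forall x\in E,\ \forall r\le1.
\end{equation}

For $g=(g_1,\dots,g_n)\in\cD(L)^n$, let $A$ be the matrix $(\Gamma(g_i,h_j))_{i,j}$. Given $\phi\in\Lip_c(X)$ and $\psi\in C^1(\setR^n)$, we expand $\cE(g_i,\phi\,\psi(H))$ and obtain
\begin{equation}\label{eq:IBP}
\int\phi\sum_jA_{ij}\,\partial_j\psi(H)=-\int\psi(H)\big(\phi Lg_i+\Gamma(g_i,\phi)\big).
\end{equation}
As $\cD(L)$ is dense in $\cD(\cE)$, we can choose $g^{(m)}\in\cD(L)^n$ whose matrices $A^{(m)}$ converge to $G$ in $L^1$ and almost everywhere.

\subsection{Equality $\alpha=n$}

The argument of this subsection is taken from \cite{EM25}. Let $\nu:=H_\#(\mu|_E)$, and let $\phi\in\Lip_c(X)$ be non-negative and equal to $1$ on $E$. By \eqref{eq:IBP}, the divergence of each row of $T^{(m)}:=H_\#(\phi A^{(m)}\mu)$ is a finite measure. Moreover $T^{(m)}$ converges in total variation to $T:=H_\#(\phi G\mu)$, and $\di T/\di\nu\ge\delta\,\mathrm{Id}$. So the set $S_m$ where $\di T^{(m)}/\di\nu$ is invertible satisfies $\nu(\setR^n\setminus S_m)\to0$. Theorem \ref{th:DR} applies to each $\nu|_{S_m}$, hence
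\begin{equation}\label{eq:ac}
H_\#(\mu|_E)\ll\leb^n.
\end{equation}
In particular $\leb^n(H(E))>0$, so $\haus^n(E)>0$. Together with \eqref{eq:lower}, this gives $n\le\alpha$. Thus $\alpha=n$. Note that \eqref{eq:ac} also implies $\mu|_E\ll\haus^n$.

\subsection{The image of a small ball}

Since $\haus^n(E)<+\infty$, the set $E\cap H^{-1}(z)$ is finite for $\leb^n$-a.e.~$z$ \cite[2.10.11]{Fe69}. By \eqref{eq:ac} and the Lusin--Novikov theorem, $E$ is, up to a null set, a countable union of Borel sets on which $H$ is injective. Using also Lusin's theorem, we may replace $E$ by countably many compact subsets and assume the following:
\begin{itemize}
\item $H$ is injective on $E$;
\item $H_\#(\mu|_E)=\theta\leb^n|_{H(E)}$, where $\theta$ is continuous and $\theta\ge\theta_0>0$;
\item for some $g\in\cD(L)^n$, the matrix $A$ is continuous and invertible on $E$;
\item the locally integrable function $q:=1+|A|+\sum_i(|Lg_i|+\gamma_{g_i})$ is bounded on $E$.
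\end{itemize}
By \cite[2.10.19(4)]{Fe69}, we have
\begin{equation}\label{eq:outside}
\int_{B_r(x)\setminus E}q=o(r^n)
\end{equation}
for $\haus^n$-a.e.~$x\in E$, hence for $\mu$-a.e.~$x\in E$.

\begin{claim}\label{claim:onto}
There is $\kappa>0$ such that, for every $x\in E$ satisfying \eqref{eq:outside},
$$
\leb^n\big(\setB_{\kappa r}(H(x))\setminus H(E\cap B_r(x))\big)=o(r^n)\qquad\text{as }r\to0.
$$
\end{claim}

\begin{proof}
Here $C$ does not depend on $x$ or $r$. After a translation we have $H(x)=0$. Replacing $g$ by $A(x)^{-1}g$, we also have $A(x)=\mathrm{Id}$; this changes $q$ by a bounded factor. Let $\ell:=\Lip(H)$ and $\phi_r:=(1-\dist(x,\cdot)/r)_+$ for $r\le1$. Define $w_r$ on $\setR^n$ by
$$
w_r(z):=\theta(rz)\,\phi_r\big((H|_E)^{-1}(rz)\big)\ \text{ if }rz\in H(E),\qquad w_r(z):=0\ \text{ otherwise}.
$$
Then $0\le w_r\le C$, the function $w_r$ vanishes outside $\setB_\ell$, and $w_r\leb^n=r^{-n}(H/r)_\#(\phi_r\mu|_E)$. We apply \eqref{eq:IBP} to $\phi_r$ and $\psi(\cdot/r)$, and multiply by $r^{1-n}$. In the sense of distributions, this reads
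\begin{equation}\label{eq:div}
\nabla w_r=b_r+\operatorname{div}e_r,
\end{equation}
where
$$
b_r:=r^{1-n}(H/r)_\#\big((\phi_rLg+\Gamma(g,\phi_r))\mu\big),\qquad
e_r:=r^{-n}(H/r)_\#\big(\phi_r(1_E\mathrm{Id}-A)\mu\big).
$$
Both measures are carried by $\setB_\ell$. By \eqref{eq:outside} and the continuity of $A$ on $E$, the mass of $e_r$ tends to $0$. By \eqref{eq:CS} and \eqref{eq:outside}, $|b_r|$ is at most $C\leb^n|_{\setB_\ell}$ plus a measure whose mass tends to $0$.

Let us show that every sequence $r\to0$ has a subsequence along which $w_r$ converges in $L^1$. Let $Y$ be the gradient of the fundamental solution of the Laplacian on $\setR^n$, so that $w_r=Y*\nabla w_r$. As $Y$ is locally integrable and the masses of $b_r$ are bounded, the functions $Y*b_r$ are precompact in $L^1_{loc}$. The remainder $w_r-Y*b_r$ is a Calderón--Zygmund operator applied to $e_r$. We apply the weak $(1,1)$ inequality to its mollifications and pass to the limit. This gives
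$$\leb^n(\{|w_r-Y*b_r|>s\})\le Cs^{-1}|e_r|(\setR^n)\qquad\forall s>0.$$
So a subsequence of $w_r$ converges in measure. It converges in $L^1$ because the functions $w_r$ are uniformly bounded and vanish outside $\setB_\ell$.

Let $w$ be such a limit. By \eqref{eq:div}, it is $C$-Lipschitz. Fix $s\in(0,1/2)$. The set $r^{-1}H(E\cap B_{sr}(x))$ lies in $\setB_{\ell s}$, and $w_r\ge\theta_0/2$ on it. By \eqref{eq:lower} and \eqref{eq:outside}, its measure is at least $s^n/C$ for small $r$. Hence $\sup_{\setB_{\ell s}}w\ge\theta_0/2$. Letting $s\to0$, we get $w(0)\ge\theta_0/2$. So $w\ge\theta_0/4$ on $\setB_\kappa$, where $\kappa:=\theta_0/(4C)$.

As this holds for every limit $w$, we obtain $\leb^n(\setB_\kappa\cap\{w_r=0\})\to0$, which is the claim.
\end{proof}

\subsection{Conclusion}

Let $E_j$ be the set of points $x\in E$ such that the measure in Claim \ref{claim:onto} is at most $\frac14\leb^n(\setB_{\kappa r/2})$ for all $r\le1/j$. These sets cover almost all of $E$.

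Take $x,x'\in E_j$ with $|H(x)-H(x')|=\kappa r$, where $0<r\le1/j$. The intersection of $\setB_{\kappa r}(H(x))$ and $\setB_{\kappa r}(H(x'))$ contains a ball of radius $\kappa r/2$. So it contains a point lying in both $H(E\cap B_r(x))$ and $H(E\cap B_r(x'))$. Since $H$ is injective on $E$, the balls $B_r(x)$ and $B_r(x')$ meet. Hence
$$\dist(x,x')\le2\kappa^{-1}|H(x)-H(x')|.$$
As $E$ is bounded, $H$ is bi-Lipschitz on $E_j$, and therefore on its closure. By \eqref{eq:ac}, each $(\overline{E_j},H)$ is a chart. Theorem \ref{th:main} is proved.

\section{A sharp upper bound on the amplitude}

In this section, we prove Theorem \ref{th:vanVleck}. For $m\in C_c^\infty(\setR^n)$ and $\lambda>0$, let $m(D/\lambda)$ be the Fourier multiplier with symbol $m(\cdot/\lambda)$, where $D=-i\nabla$.

\begin{lemma}\label{lem:WKB}
Let $\psi:\setR^n\to\setR$ be Lipschitz and $g\in L^2(\setR^n)$. Then $e^{-i\lambda\psi}m(D/\lambda)(ge^{i\lambda\psi})$ converges to $m(\nabla\psi)g$ in $L^2$ as $\lambda\to+\infty$.
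\end{lemma}

\begin{proof}
Write $m(\xi)=\int\check m(v)e^{-iv\cdot\xi}\di v$ with $\check m\in L^1$. The value of our function at $z$ is
$$
\int\check m(v)\,g(z-v/\lambda)\,e^{i\lambda(\psi(z-v/\lambda)-\psi(z))}\di v.
$$
For fixed $v$, the factor multiplying $\check m(v)$ has $L^2$-norm $\|g\|_2$. By Rademacher's theorem, it converges in $L^2$ to $ge^{-iv\cdot\nabla\psi}$. We conclude by dominated convergence in $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:vanVleck}]
Up to a null set, $E$ is a countable disjoint union of admissible sets, and their images under $H$ are disjoint. So we may assume that $E$ is admissible. It is enough to treat $W=Q'\times Q$, where $Q$ and $Q'$ are closed cubes. Replacing $E$ by $E\cap H^{-1}(Q')$, we are reduced to proving
\begin{equation}\label{eq:goal}
\iint_Sa^2\le\leb^n(H(E))\,\leb^n(Q),\qquad S:=\{(x,y)\in E\times K:\xi(x,y)\in Q\},
\end{equation}
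for any compact set $K\subset X$. For $y\in K$, let $\psi_y$ be the McShane extension to $\setR^n$ of $\frac12\dist^2(H^{-1}(\cdot),y)$, taken with a Lipschitz constant independent of $y$. It depends continuously on $y$, so $\xi(x,y)=\nabla\psi_y(H(x))$ is jointly measurable.

Let $\chi:=1_S\min(a,N)$ with $N>0$, and let $m\in C_c^\infty(\setR^n)$ be real and equal to $1$ on $Q$. Let $\theta$ be the density of $H_\#(\mu|_E)$. Define $U:L^2(X)\to L^2(\setR^n)$ by $Uf:=\sqrt\theta\,f\circ(H|_E)^{-1}$ on $H(E)$ and $Uf:=0$ elsewhere, so that $U^*U=1_E$. The operator $B:=U^*m(D/(2\tau))U$ satisfies
$$
\|B\|_{\HS}^2\le\|1_{H(E)}m(D/(2\tau))\|_{\HS}^2=\Big(\frac\tau\pi\Big)^n\leb^n(H(E))\int_{\setR^n}m^2.
$$
Set $T_\tau:=\chi e^{(\eta+i\tau)\dist^2}$. For $y\in K$ we have $UT_\tau(\cdot,y)=g_ye^{2i\tau\psi_y}$, where $g_y$ does not depend on $\tau$ and $m(\nabla\psi_y)g_y=g_y$. Lemma \ref{lem:WKB} and dominated convergence in $y$ give $\|BT_\tau-T_\tau\|_2\to0$. By Lemma \ref{lem:two}, it follows that
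$$
\limsup_{\tau\to+\infty}|I_\tau(T_\tau)|\le e^{\eta R^2}\Big(\leb^n(H(E))\int_{\setR^n}m^2\Big)^{1/2}\|\chi\|_2.
$$
By Proposition \ref{prop:PL} and Fatou's lemma, the left-hand side is at least $\iint\chi a\ge\|\chi\|_2^2$. We obtain \eqref{eq:goal} by letting $\eta\to0$, then $m\to1_Q$ in $L^2$, and finally $N\to+\infty$.
\end{proof}

\section{Euclidean structure of the tangent cones}

In this section, we prove Theorem \ref{th:tangent} and Corollary \ref{cor:bounds}. Let $(E,H)$ be one of the charts built in Section 4. We identify $E$ with $\Omega:=H(E)$, so that $\dist$ becomes a Lipschitz function on $\Omega\times\Omega$, and we extend it to a Lipschitz function $\Delta$ on $\setR^{2n}$. Set $\zeta(z,z'):=\nabla_z\Delta(z,z')$. Then $\xi=\Delta\,\zeta$ a.e.~on $\Omega\times\Omega$.

We use Theorem \ref{th:Kirchheim}, the theorems of Egorov and Lusin, and the assumption on $a$. After replacing $\Omega$ by countably many compact subsets, we may assume that:
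\begin{itemize}
\item $a\ge c>0$ a.e.~on $\Omega\times\Omega$;
\item $\theta$, $G$ and $N_z$ are continuous on $\Omega$, with $\theta>0$ and $G$ invertible;
\item $\dist(z,z')=N_z(z-z')+o(|z-z'|)$ uniformly on $\Omega$.
\end{itemize}
Since $\dist(\cdot,z')$ is $1$-Lipschitz for $\dist$, the dual norm satisfies $N_z^*(\zeta(z,z'))\le1$ a.e. Moreover, for any $z'\in\Omega$,
\begin{equation}\label{eq:chain}
\Gamma(\dist(\cdot,z'))=\zeta(\cdot,z')\cdot G\zeta(\cdot,z')\qquad\text{a.e.~on }\Omega.
\end{equation}
Indeed, outside a set of arbitrarily small measure, $\Delta(\cdot,z')$ agrees to first order with a $C^1$ function \cite[3.1.16]{Fe69}, to which the chain rule applies.

\step{1}{The eikonal equation $\zeta\cdot G\zeta=1$ holds a.e.~on $\Omega\times\Omega$}

For $x\in E$ and $j\ge1$, let $S_{x,j}:=\{y'\in E:u_t(x,y')\ge1/j\text{ for all }t\le1/j\}$. Call a pair $(x,y)\in E\times E$ \emph{good} if $x\ne y$ and $y$ is a Lebesgue density point of some $S_{x,j}$. Almost every pair is good.

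Fix $y\in E$ such that $(x,y)$ is good for a.e.~$x\in E$. We apply Lemma \ref{lem:Davies} with $f=1_{E\cap B_{1/\lambda}(y)}$ and $\rho=\min(\dist(\cdot,y),1+\diam E)$. As $\|e^{\lambda\rho}f\|_2^2\le C\lambda^{-n}$, we get
\begin{equation}\label{eq:Agmon}
\int(1-\Gamma(\rho))J_\lambda\le C,\qquad\text{where }J_\lambda(x):=\lambda^{n+2}\int_0^{+\infty}f_t(x)^2\di t.
\end{equation}
Let $(x,y)$ be good, set $d:=\dist(x,y)$, and suppose $|t-d/(2\lambda)|\le\lambda^{-3/2}$. For large $\lambda$, integrating the heat kernel over $S_{x,j}\cap B_{1/\lambda}(y)$ gives
$$
f_t(x)\ge c_1\lambda^{-n}t^{-n/2}\exp\Big(-\frac{(d-2\lambda t)^2+2d\lambda^{-1}+\lambda^{-2}}{4t}\Big)\ge c_2\lambda^{-n/2},
$$
with $c_1,c_2>0$ independent of $\lambda$ and $t$. So $J_\lambda(x)\ge2c_2^2\lambda^{1/2}\to+\infty$. By \eqref{eq:Agmon} and Fatou's lemma, $\Gamma(\rho)=1$ a.e.~on $E$. We conclude with \eqref{eq:chain}.

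\step{2}{Blow-up at a density point}

Let $z_0$ be a density point of $\Omega$. After an affine change of $H$, we have $z_0=0$ and $G(0)=\mathrm{Id}$. Set
$$N:=N_0,\qquad\Omega_r:=\setB_1\cap r^{-1}\Omega,\qquad\Delta_r(z,z'):=r^{-1}\Delta(rz,rz'),\qquad\zeta_r:=\nabla_z\Delta_r.$$
The functions $\Delta_r$ are equi-Lipschitz and converge uniformly on $\setB_1\times\setB_1$ to $N(z-z')$. Hence $\zeta_r$ converges weakly to $\nabla N(z-z')$.

Consider the bounded functions $N(z-z')-\zeta_r\cdot(z-z')$. By Euler's identity, their integrals tend to $0$. Their negative parts tend to $0$ in $L^1$, since $N^*(\zeta_r)\le1+o(1)$ on $\Omega_r\times\Omega_r$. So they tend to $0$ in $L^1$. Along a suitable sequence $r\to0$, for a.e.~$(z,z')$, every limit point $\zeta_0$ of $\zeta_r(z,z')$ therefore satisfies $N^*(\zeta_0)\le1$ and $\zeta_0\cdot(z-z')=N(z-z')$. This says that $\zeta_0$ is a subgradient of $N$ at $z-z'$. Thus $\zeta_r\to\nabla N(z-z')$ almost everywhere.

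We draw two consequences. First, Step 1 gives $|\nabla N|=1$ a.e. Second, let $Q\subset\setR^n$ be open. Theorem \ref{th:vanVleck} with $W=\setB_r\times rQ$ gives
$$\leb^{2n}\big(\{(z,z')\in\Omega_r\times\Omega_r:\Delta_r\zeta_r\in Q\}\big)\le C\leb^n(Q).$$
By Fatou's lemma, the same bound holds for $\{(z,z')\in\setB_1\times\setB_1:F(z-z')\in Q\}$, where $F:=N\nabla N$. As $F$ is homogeneous, the preimage under $F$ of any null set is null.

\step{3}{The norm $N$ is Euclidean}

By Alexandrov's theorem, $N$ is twice differentiable almost everywhere. Homogeneity gives $\nabla^2N(z)\,z=0$, and $|\nabla N|=1$ gives $\nabla^2N(z)\,\nabla N(z)=0$, for a.e.~$z$. Let $Z$ be the set where $\nabla N(z)$ and $z$ are linearly independent. Almost everywhere on $Z$, the differential $N\nabla^2N+\nabla N\otimes\nabla N$ of $F$ has rank at most $n-1$. By the area formula \cite[3.1.8 and 3.2.3]{Fe69}, $F$ maps a subset of full measure of $Z$ into a null set. So $Z$ is null by Step 2. Hence $\nabla N(z)=z/|z|$ a.e., that is, $N=|\cdot|$.

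By the continuity of $N_z$ and $G$, the map $H$, normalized as in Step 2, has the required properties on a neighborhood of $z_0$ in $\Omega$. Countably many such neighborhoods cover almost all of $\Omega$, and Theorem \ref{th:tangent} is proved.

\begin{proof}[Proof of Corollary \ref{cor:bounds}]
Theorems \ref{th:main} and \ref{th:tangent} apply. Integrating the lower bound with $t=r^2$ gives $\mu(B_r(x))\le C'r^n$ for $r\le1$, and Lemma \ref{lem:admissible}(b) gives $\mu(B_r(x))\ge c'r^n$. So $\mu$ is doubling at small scales. Almost every point $x$ of a chart $(E,H)$ is then a density point of $E$, with $H(x)$ a density point of $H(E)$. At such a point, $X$ and $E$ have the same tangent cones. By Theorem \ref{th:tangent}, at a.e.~point these cones are $(1+\eps)$-bi-Lipschitz to $\setR^n$ for every $\eps>0$, hence isometric to $\setR^n$.
\end{proof}

\section{Case of an asymptotically Euclidean heat kernel}

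In this section, we prove Theorem \ref{th:rigidity}. We show that the heat kernel is exactly Gaussian. The conclusion then follows from \cite[Th.~1.1]{CT19}, which states that a complete metric measure space with a symmetric Dirichlet form whose heat kernel is
$$\bP_t(x,y):=(4\pi t)^{-\alpha/2}e^{-\frac{\dist^2(x,y)}{4t}}$$
is $\setR^\alpha$ with its Lebesgue measure, $\alpha$ being an integer.

Fix $x\in X$. Set $\sigma:=\dist^2(x,\cdot)/4$, $u:=u_t(x,\cdot)$ and $\delta:=\sigma-\Gamma(\sigma)$. By \eqref{eq:A}, we have $\delta\ge0$. Let $\cA$ be the algebra of bounded compactly supported functions in $\cD(\cE)$. For $\psi\in\cA$, set
$$
Z\psi:=\Gamma(\sigma,\psi)+\frac\alpha2\psi,\qquad\Lambda(\psi):=\int Z\psi.
$$
The function $u$ belongs to $\cD_{loc}(\cE)$, and it is bounded on any given compact set when $t$ is small. We test the heat equation for $p(x,\cdot,t)=u\,\bP_t(x,\cdot)$ against $\psi/\bP_t(x,\cdot)$ and multiply by $t$. This gives
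\begin{equation}\label{eq:transport}
\int uZ\psi=t\int\psi\,\partial_tu+t\,\cE(u,\psi)+\frac1t\int\psi u\delta+\int\psi\,\Gamma(\sigma,u).
\end{equation}
We write $\langle\cdot\rangle_T$ for the average over $t\in[T,2T]$ with respect to $\di t/t$.

\step{1}{$\delta=0$ and $\Lambda\ge0$}

Take $\psi=\phi^2u$ with $\phi\in\cA$. The terms containing $\Gamma(\sigma,u)$ cancel, and \eqref{eq:transport} becomes
$$
\int u^2Z(\phi^2)=\frac t2\frac{\di}{\di t}\int\phi^2u^2+t\,\cE(\phi u)-t\int u^2\di\Gamma(\phi)+\frac1t\int\phi^2u^2\delta,
$$
where $u$ is taken quasi-continuous. Since $u\to1$ uniformly near $\supp\phi$, the averages of the first and third terms on the right tend to $0$ with $T$. Hence
\begin{equation}\label{eq:positive}
\Lambda(\phi^2)=\lim_{T\to0}\Big\langle t\,\cE(\phi u)+\frac1t\int\phi^2u^2\delta\Big\rangle_T.
\end{equation}
The left-hand side is finite, so $\delta=0$ a.e., and $\Lambda(\phi^2)\ge0$. Given a non-negative $\psi\in\cA$, we take $\phi=\zeta\sqrt{\psi+\eps}$, with $\zeta\in\Lip_c(X)$ equal to $1$ near $\supp\psi$. Letting $\eps\to0$ gives $\Lambda(\psi)\ge0$.

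\step{2}{$\Lambda=0$}

Fix a non-negative $\psi\in\cA$. By Step 1, $|\Lambda(\psi(u-1))|\le\Lambda(\psi)\sup_{\supp\psi}|u-1|$. Therefore
$$
\int\psi\,\Gamma(\sigma,u)=\Lambda(\psi(u-1))-\int(u-1)Z\psi\longrightarrow0\qquad\text{as }t\to0.
$$
Next, we use \eqref{eq:positive} with $\phi=1$ near $\supp\psi$. By the Cauchy--Schwarz inequality, it gives $\langle t\,\cE(u,\psi)\rangle_T=O(\sqrt T)$. Averaging \eqref{eq:transport} and letting $T\to0$, we obtain $\Lambda(\psi)=0$. By linearity, $\Lambda=0$ on $\cA$.

\step{3}{Identification of the heat kernel}

Taking $\psi=\beta(\sigma)$, we get $\int(\sigma\beta'(\sigma)+\frac\alpha2\beta(\sigma))=0$ for all $\beta\in C^1_c([0,+\infty))$. So $\sigma_\#\mu$ is a multiple of $s^{\alpha/2-1}\di s$, that is, $\mu(B_r(x))=C_xr^\alpha$ for all $r>0$. Comparing large balls shows that $C_x$ does not depend on $x$. Thus $c:=\int\bP_t(x,\cdot)$ is a positive constant, independent of $x$ and $t$.

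The function $\bP_t(x,\cdot)$ belongs to $\cD(\cE)$, by \eqref{eq:A} and its Gaussian decay. Since $\delta=0$ and $\Lambda=0$, the constant function $1$ also solves \eqref{eq:transport}. This means that $\cE(\bP_t(x,\cdot),f)=-\int f\,\partial_t\bP_t(x,\cdot)$ for all $f\in\cA$, hence for all $f\in\cD(\cE)$ by regularity. So $\bP_t(x,\cdot)$ solves the heat equation in $L^2$, and $\bP_{t+s}(x,\cdot)=P_t[\bP_s(x,\cdot)]$.

As operators on $L^2$, we thus have $\bP_{t+s}=\bP_sP_t$. Moreover $\bP_s\to c\,\mathrm{Id}$ strongly as $s\to0$, because the symmetric kernels $c^{-1}\bP_s$ form an approximation of the identity. Hence $\bP_t=cP_t$, that is, $u_t=1/c$ almost everywhere. Since $u_t\to1$, we get $c=1$. So the continuous function $\bP_t(x,y)$ is a heat kernel for $\cE$, and Theorem \ref{th:rigidity} follows.

\end{document}
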